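\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\fip}[2]{\langle #1,#2\rangle_{\Theta}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{A Roth theorem for solvable groups along Hardy sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bergelson and Leibman showed that the ergodic Roth theorem fails in every finitely generated solvable group that is not virtually nilpotent. We prove that it holds in all solvable groups once one of the two linear iterates is replaced by a curved one. If $T,S$ generate a virtually solvable group and $1<c<2$, then the averages of $T^nf\cdot S^{[n^c]}g$ converge in the mean to the product of the invariant parts of $f$ and $g$. We determine all Hardy sequences of subquadratic growth that can take the place of $[n^c]$. The result fails for an elementary amenable group, and it characterizes the virtually solvable groups among finitely generated linear groups. We give applications to recurrence, topological dynamics, and combinatorics.
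\end{abstract}

\subjclass[2020]{Primary: 37A30; Secondary: 37A15, 05D10, 20F16}
\keywords{Multiple ergodic averages, recurrence, solvable groups, Hardy fields.}

\maketitle

\section{Introduction}

Since Furstenberg's proof of Szemer\'edi's theorem \cite{Fu77}, three-point patterns in dense sets have been studied through the averages
\begin{equation}\label{E:linear}
\frac1N\sum_{n=1}^N f(T^nx)\cdot g(S^nx),
\end{equation}
where $T,S$ are invertible measure preserving transformations of a probability space $(X,\X,\mu)$ and $f,g\in L^\infty(\mu)$. For commuting $T,S$, the associated recurrence property is due to Furstenberg and Katznelson \cite{FK78}, and mean convergence to Conze and Lesigne \cite{CL84}. Both results survive when $T,S$ generate a nilpotent group \cite{BL02}. In that setting one can even use any number of polynomial iterates, by theorems of Leibman \cite{Le98} and Walsh \cite{Wa12}.

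The next class of groups behaves very differently. Bergelson and Leibman \cite{BL04} proved that every finitely generated solvable group that is not virtually nilpotent has an action in which, for suitable elements $T,S$, the averages \eqref{E:linear} diverge. It also has one in which $T^{-n}A\cap S^{-n}A$ is null for all $n\in\N$ although $\mu(A)>0$. For this reason nilpotency has served as the standing hypothesis of the subject.

A parallel theory deals with iterates that come from Hardy fields. For commuting transformations and distinct positive non-integers $c_1,\ldots,c_\ell$, Frantzikinakis \cite{Fr15} showed that the averages of $T_1^{[n^{c_1}]}f_1\cdots T_\ell^{[n^{c_\ell}]}f_\ell$ converge to the product of the invariant parts of the functions. Much more general families of Hardy sequences are treated in \cite{DKKST}, again for commuting transformations. Limits of polynomial averages in $2$-step nilpotent groups are studied in \cite{KKS26}. With no assumption on the transformations, convergence and recurrence fail \cite{FLW12}. The closest positive result without commutativity that we know of is in \cite{Fr22}, where the averages of $T^nf\cdot S^{[n^c]}g$ are evaluated for $T$ of zero entropy.

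In this article we show that for Hardy sequences nilpotency is not the boundary. If $T,S$ generate a solvable group, of any derived length, and $1<c<2$, then
\begin{equation}\label{E:power}
\lim_{N\to\infty}\frac1N\sum_{n=1}^N T^nf\cdot S^{[n^c]}g=\E(f|\cI_T)\cdot \E(g|\cI_S)
\end{equation}
in $L^2(\mu)$, where $\cI_T$ and $\cI_S$ are the $\sigma$-algebras of invariant sets. It follows that every $A\in\X$ satisfies
$$
\lim_{N\to\infty}\frac1N\sum_{n=1}^N\mu(A\cap T^{-n}A\cap S^{-[n^c]}A)\geq \mu(A)^3.
$$
This covers all actions of the lamplighter groups, the solvable Baumslag--Solitar groups, the polycyclic groups, and the affine groups of fields. To our knowledge, no result of this kind with a superlinear iterate was known for all actions of a solvable group of exponential growth.

Very little curvature is needed. The iterates $(n,n)$ are bad by \cite{BL04}, but the same formula holds for $(n,\,n+[(\log n)^2])$. At the other end of our range it holds for $(n,\,[n^2/\log n])$. On the other hand, the algebraic hypothesis cannot be relaxed to amenability.

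The van der Corput induction of \cite{Be87}, on which \cite{Fr15} and the results for nilpotent groups are modeled, ends because repeated differencing trivializes a polynomial sequence. In a solvable group it need not end. We replace it with an induction on the derived length, carried out for unitary representations. This method has a limitation: it handles one linear iterate, one iterate of subquadratic growth, and any number of sublinear ones. We do not obtain the full theorem of \cite{Fr15} for solvable groups; see Section~\ref{SS:further}.

\section{Main results}

\subsection{Our setup}
By a \emph{system} $(X,\X,\mu,T,S)$ we mean a Lebesgue probability space with two invertible measure preserving transformations, which need not commute. It is \emph{virtually solvable} if the group generated by $T,S$ has a solvable subgroup of finite index. For a unitary operator $V$, we write $P_V$ for the orthogonal projection onto the $V$-invariant vectors. Thus $P_Tf=\E(f|\cI_T)$.

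\begin{definition}
A Hardy field function $a\colon[1,\infty)\to\R$ is \emph{subquadratic} if $a(t)/t^2\to0$. It is \emph{admissible} if, in addition,
$$
|a(t)-\alpha t|/\log t\to\infty\quad\text{for every }\alpha\in\R.
$$
\end{definition}

\subsection{Results in ergodic theory}
\subsubsection{The limit formula}
Our main result is the following.

\begin{theorem}\label{T:main}
Let $a$ be admissible. Then for every virtually solvable system $(X,\X,\mu,T,S)$ and all $f,g\in L^\infty(\mu)$ we have
\begin{equation}\label{E:main}
\lim_{N\to\infty}\frac1N\sum_{n=1}^N T^nf\cdot S^{[a(n)]}g=P_Tf\cdot P_Sg
\end{equation}
in $L^2(\mu)$. If a subquadratic Hardy field function is not admissible, then \eqref{E:main} fails for a pair of circle rotations.
\end{theorem}

The same argument gives a mean ergodic theorem for non-commuting operators.

\begin{theorem}\label{T:operators}
Let $a$ be admissible and let $T,S$ be unitary operators that generate a virtually solvable group. Then $\frac1N\sum_{n=1}^NS^{-[a(n)]}T^n$ converges strongly to $P_SP_T$.
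\end{theorem}

Sublinear iterates can be added with no further algebraic assumption.

\begin{theorem}\label{T:several}
Let $(X,\X,\mu,T,S)$ be a virtually solvable system and $R_1,\ldots,R_\ell$ be arbitrary invertible measure preserving transformations of $X$. Let $0<c_1<\cdots<c_\ell<1<c<2$. Then for all $f,g,h_1,\ldots,h_\ell\in L^\infty(\mu)$ we have, in $L^2(\mu)$,
$$
\lim_{N\to\infty}\frac1N\sum_{n=1}^N T^nf\cdot S^{[n^c]}g\cdot\prod_{i=1}^\ell R_i^{[n^{c_i}]}h_i
=P_Tf\cdot P_Sg\cdot\prod_{i=1}^\ell P_{R_i}h_i.
$$
\end{theorem}

\subsubsection{Multiple recurrence}
Chu \cite[Lemma 1.6]{Chu11} proved that
$$
\int f\cdot\E(f|\X_1)\cdots\E(f|\X_k)\,d\mu\geq\Big(\int f\,d\mu\Big)^{k+1}
$$
for every bounded $f\geq0$ and all sub-$\sigma$-algebras $\X_1,\ldots,\X_k$. Together with Theorem~\ref{T:main}, this gives:

\begin{corollary}\label{C:rec}
Let $a$ be admissible. For every virtually solvable system and every $A\in\X$,
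$$
\lim_{N\to\infty}\frac1N\sum_{n=1}^N\mu(A\cap T^{-n}A\cap S^{-[a(n)]}A)\geq\mu(A)^3.
$$
\end{corollary}

In the same way, Theorem~\ref{T:several} gives the lower bound $\mu(A)^{\ell+3}$ for the longer pattern.

\subsubsection{The role of solvability}

\begin{theorem}\label{T:counter}
Let $a$ be admissible and suppose that $a(t)/t\to+\infty$.

\textup{(i)} There are systems in which $T,S$ generate an elementary amenable group and the averages in \eqref{E:main} diverge. There are also such systems with a set $A$ of measure $1/2$ for which $T^{-n}A\cap S^{-[a(n)]}A=\emptyset$ for all large $n$.

\textup{(ii)} A finitely generated linear group is virtually solvable if and only if \eqref{E:main} holds for every measure preserving action of the group and every two of its elements. The same is true with the conclusion of Corollary~\ref{C:rec} in place of \eqref{E:main}.
\end{theorem}

\subsection{Results in topological dynamics and combinatorics}
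The next result is deduced from the limit formula in the same way as its commutative counterpart in \cite{Fr15}.

\begin{theorem}
Let $a$ be admissible and let $T,S$ be minimal homeomorphisms of a compact metric space $X$ that generate a virtually solvable group. Then the sequence $(T^nx,S^{[a(n)]}x)$ is dense in $X\times X$ for a residual set of $x\in X$.
\end{theorem}

\begin{proof}
The group is amenable, so it preserves a Borel probability measure, which has full support by minimality. Let $U,V$ be non-empty open sets. Visit times in a minimal system have bounded gaps, so $P_T{\bf 1}_U$ and $P_S{\bf 1}_V$ are positive almost everywhere. By Theorem~\ref{T:main}, the open set $\bigcup_n(T^{-n}U\cap S^{-[a(n)]}V)$ has full measure and is therefore dense. Now let $U,V$ run through a countable base.
\end{proof}

The combinatorial consequence is uniform over all groups of a given derived length.

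\begin{theorem}\label{T:comb}
Let $a$ be admissible, $r\in\N$, and $\varepsilon>0$. There is $N_0\in\N$ with the following property. Suppose that a solvable group of derived length at most $r$ acts on a finite set $\Omega$, that $t,s$ are two of its elements, and that $E\subset\Omega$ has size $\delta|\Omega|$. Then for some $n\in\{1,\ldots,N_0\}$,
$$
\big|\{x\in\Omega\colon x,\ t^nx,\ s^{[a(n)]}x\in E\}\big|\geq(\delta^3-\varepsilon)|\Omega|.
$$
\end{theorem}

\begin{proof}
Let $\Gamma$ be the free solvable group of derived length $r$ on two generators, acting on $\Omega$ through $t,s$. The map $x\mapsto({\bf 1}_E(\gamma x))_{\gamma\in\Gamma}$ sends the uniform measure on $\Omega$ to a shift invariant measure on $\{0,1\}^\Gamma$. If there were a counterexample for every $N_0$, a weak$^*$ limit point of these measures would contradict Corollary~\ref{C:rec}, with $A$ the set of points whose coordinate at the identity is $1$.
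\end{proof}

For instance, take the affine group of $\mathbb F_p$. For every $\delta>0$ there is $N_0$ such that, for every prime $p$ and every $b\in\mathbb F_p^\times$, each subset of $\mathbb F_p$ of density at least $\delta$ contains $x,\ x+n,\ b^{[n^{3/2}]}x$ for some $n\leq N_0$ and at least $\delta^3p/2$ values of $x$.

\subsection{Key ingredients and proof plan}
\subsubsection{Key ingredients}
Three tools enter the proof of Theorem~\ref{T:main}.

\medskip\noindent\emph{Step sequences.} On suitable long intervals, the gap $[a(n+h)]-[a(n)]$ is a step function of the fractional part of $a(n)$. Sequences of this kind form a class that is closed under shifts and under arbitrary pointwise operations. This is where subquadratic growth is used.

\medskip\noindent\emph{Fiberwise tensor squares.} Following Mackey \cite{Ma58}, we decompose a unitary representation over the dual of an abelian normal subgroup. That subgroup acts on the fibers by scalars. If we tensor each fiber with its conjugate, the scalars cancel and we get a representation of the quotient group. This is a Hilbert space analogue of the relative products of Furstenberg \cite{Fu77} and Zimmer \cite{Zi76}.

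\medskip\noindent\emph{A normalized van der Corput inequality.} The measure on the dual group is only quasi-invariant, and the fiberwise norms are only square integrable. We therefore use a weighted form of van der Corput's inequality in which every expression is homogeneous of degree one (Proposition~\ref{P:vdc}).

\subsubsection{Combining the key ingredients}
We call a pair of unitary operators good if it obeys a limit formula when tested against step sequences. Commuting pairs are good by exponential sum estimates (Section~\ref{S:step}). The main step, Proposition~\ref{P:ext}, shows that a pair is good whenever its fiberwise tensor square is good. The estimates of Section~\ref{S:corr} first reduce this to vectors on which $T$ acts as multiplication by a function. They then reduce it further to the case where that function is $S$-invariant, which is a commuting situation. Induction on the derived length shows that all virtually solvable pairs are good. One more application of the main step, to $L^2(\mu)$ viewed as a bundle over $X$, gives \eqref{E:main}.

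\subsection{Further directions}\label{SS:further}
Our argument needs the differences of the first iterate to be bounded, and those of the second to take only a few values on long intervals. It does not answer the following questions.

\begin{problem}
Does the limit formula of \cite{Fr15} hold for $T_1^{[n^{c_1}]},\ldots,T_\ell^{[n^{c_\ell}]}$, with arbitrary distinct positive non-integer exponents, when $T_1,\ldots,T_\ell$ generate a solvable group?
\end{problem}

\begin{problem}
Do the averages of $T^nf\cdot S^{n^2}g$ converge in the mean in every solvable system?
\end{problem}

\begin{problem}
Does \eqref{E:power} hold almost everywhere in every solvable system?
\end{problem}

\subsection{Notational conventions}
We write $[x]$ and $\{x\}$ for the integer and fractional parts of $x$, and put $e(x)=e^{2\pi ix}$ and $Tf=f\circ T$. The symbols $\E_{n\leq N}$ and $\E_{n\in I}$ denote averages over $\{1,\ldots,N\}$ and over $I$. Inner products are linear in the first variable. All groups of operators below are countable, so we may assume that Hilbert spaces are separable. In Sections~\ref{S:back}--\ref{S:proof} we fix an admissible function $a$ and set
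$$
v_n=[a(n)].
$$

\section{Background material}\label{S:back}

\subsection{Basic facts about Hardy fields}
A Hardy field is a field of germs at $+\infty$ of real functions that is closed under differentiation. Every element of a Hardy field is eventually monotone, so it has a limit in $[-\infty,+\infty]$. Every Hardy field can be enlarged to contain $\R$, $t$, and $\log t$. See \cite{Bos94} and the references there. These facts justify our uses of l'H\^opital's rule.

\begin{lemma}\label{L:hardy}
We have $a''(t)\to0$ and $t^2|a''(t)|\to\infty$. Moreover, for large $t$ and $t\leq s\leq2t$, the ratio $a''(s)/a''(t)$ lies between two positive constants.
\end{lemma}

\begin{proof}
The limit of $a''$ is $0$ because $a$ is subquadratic. If $|a'|\to\infty$, then $a''$ is not integrable at infinity, so $t^2|a''(t)|$ is unbounded and hence tends to infinity. If $a'\to\alpha\in\R$, the same conclusion follows by applying l'H\^opital's rule twice to $(a(t)-\alpha t)/\log t$. Finally,
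$$
\lim_{t\to\infty}\frac{ta'''(t)}{a''(t)}=\lim_{t\to\infty}\frac{\log|a''(t)|}{\log t}\in[-2,0],
$$
and the last claim follows by integrating $a'''/a''$ from $t$ to $s$.
\end{proof}

\subsection{Hilbert bundles}\label{SS:bundles}
Let $(\Theta,\sigma)$ be a Lebesgue space of finite measure and let $H=\int^\oplus_\Theta H_\theta\,d\sigma(\theta)$ be a direct integral of non-zero Hilbert spaces. For $F,F'\in H$, we denote by $\fip{F}{F'}\in L^1(\sigma)$ the function $\theta\mapsto\ip{F(\theta)}{F'(\theta)}$, and we put $|F|=\fip{F}{F}^{1/2}$. A \emph{multiplier} is a measurable function $\lambda\colon\Theta\to\C$ of modulus $1$. We identify it with the unitary operator $F\mapsto\lambda F$.

A unitary operator $V$ on $H$ is \emph{fibered} if
$$
(VF)(\theta)=J_V(\theta)^{1/2}\,U_V(\theta)F(\tau_V\theta),
$$
where $\tau_V$ is an invertible non-singular transformation of $\Theta$, $J_V=d(\sigma\circ\tau_V)/d\sigma$, and $U_V(\theta)\colon H_{\tau_V\theta}\to H_\theta$ is a measurable field of unitary operators. These data are determined almost everywhere by $V$. We use the following form of the spectral theorem (see \cite{Ma58} and \cite[Chapter IV, Section 8]{Ta79}).

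\begin{theorem}\label{T:mackey}
Let $G$ be a countable group of unitary operators on $H$, and let $M$ be an abelian normal subgroup. Then $H$ has a direct integral decomposition in which every element of $M$ is a multiplier and every element of $G$ is fibered.
\end{theorem}

Put $\tilde H=\int^\oplus_\Theta H_\theta\otimes\overline{H_\theta}\,d\sigma(\theta)$. A fibered operator $V$ induces unitary operators $\hat V$ on $L^2(\sigma)$ and $\tilde V$ on $\tilde H$ by
$$
\hat V\phi=J_V^{1/2}\,\phi\circ\tau_V,\qquad
\tilde VZ=J_V^{1/2}\,(U_V\otimes\overline{U_V})\,Z\circ\tau_V.
$$
The maps $V\mapsto\hat V$ and $V\mapsto\tilde V$ are homomorphisms, and
\begin{equation}\label{E:kill}
\tilde\lambda=\mathrm{Id}\quad\text{for every multiplier }\lambda.
\end{equation}
We have $|VF|=\hat V|F|$ and $|\tilde VZ|=\hat V|Z|$. If $\Phi\in L^2(\sigma)$ and $|F|,|F'|$ are at most a constant multiple of $\Phi$, then $F\otimes\overline{F'}/\Phi\in\tilde H$ and
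\begin{equation}\label{E:equiv}
\tilde V\Big(\frac{F\otimes\overline{F'}}{\Phi}\Big)=\frac{VF\otimes\overline{VF'}}{\hat V\Phi}.
\end{equation}
Here and below, tensor products are taken fiberwise and $0/0=0$.

We may replace $\sigma$ by an equivalent finite measure $\sigma'$, provided that we multiply all elements of $H$, $\tilde H$, and $L^2(\sigma)$ by $(d\sigma/d\sigma')^{1/2}$. This identification respects all the constructions above, since they are homogeneous of degree one.

\begin{lemma}\label{L:finite}
Let $V$ be fibered. There is a $\tau_V$-invariant set $\Theta_V$ on which $\sigma$ is equivalent to a finite $\tau_V$-invariant measure, and outside of which every $\tilde V$-invariant vector vanishes.
\end{lemma}

\begin{proof}
Consider the finite $\tau_V$-invariant measures that are absolutely continuous with respect to $\sigma$. This class is closed under summable series. So it contains a measure whose density is positive on a set $\Theta_V$ of the largest possible $\sigma$-measure, and every measure in the class is carried by $\Theta_V$. If $\tilde VZ=Z$, then $\hat V|Z|=|Z|$, so $|Z|^2\,d\sigma$ belongs to the class.
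\end{proof}

\subsection{A relative form of Wiener's lemma}
For a finite positive measure $\rho$ on the unit circle, write $\hat\rho(m)=\int z^m\,d\rho(z)$.

\begin{lemma}\label{L:wiener}
Let $\cI$ be a sub-$\sigma$-algebra on $\Theta$, and let $(\rho_\theta)$ be an $\cI$-measurable family of finite positive measures on the unit circle. There is an $\cI$-measurable multiplier $\lambda$ such that, for almost every $\theta$,
$$
\lim_{M\to\infty}\E_{m,m'\leq M}|\hat\rho_\theta(m-m')|^2\leq\hat\rho_\theta(0)\cdot\rho_\theta(\{\lambda(\theta)\}).
$$
\end{lemma}

\begin{proof}
By Wiener's lemma, the limit equals $\sum_z\rho_\theta(\{z\})^2$. If $\rho_\theta$ has atoms, let $\lambda(\theta)$ be the one with the smallest argument among the finitely many atoms of maximal mass. Otherwise let $\lambda(\theta)=1$.
\end{proof}

\section{Step sequences and the commuting case}\label{S:step}

\subsection{Exponential sums}
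Let
$$
L(t)=\min\big\{|a''(t)|^{-3/4},\ t^{1/2}|a''(t)|^{-1/4}\big\}.
$$
By Lemma~\ref{L:hardy},
\begin{equation}\label{E:L}
L(t)^2|a''(t)|\to\infty,\qquad L(t)|a''(t)|\to0,\qquad L(t)/t\to0.
\end{equation}
Choose a large integer $m_1$, and define
$$
m_{j+1}=m_j+\lceil L(m_j)\rceil,\qquad I_j=[m_j,m_{j+1})\cap\N,\qquad\alpha_j=a'(m_j).
$$
We ignore the finitely many $n<m_1$. Since $|I_j|/m_j\to0$, the Ces\`aro averages of a bounded sequence change by $o(1)$ if we replace its terms on each $I_j$ by their average over $I_j$.

\begin{lemma}\label{L:exp}
Let $J$ range over the subintervals of $[0,1)$. As $j\to\infty$:

\textup{(i)} $\sup_J\big|\E_{n\in I_j}{\bf 1}_J(\{a(n)\})-|J|\big|\to0$;

\textup{(ii)} $\sup_J\big|\E_{n\in I_j}{\bf 1}_J(\{a(n)\})\,e(\xi n-\eta v_n)\big|\to0$ for every $(\xi,\eta)\in[0,1)^2$ other than $(0,0)$.
\end{lemma}

\begin{proof}
We use van der Corput's estimate \cite[Chapter 1, Theorem 2.7]{KN74}: if $p<q$ are integers and $|\phi''|\geq\rho>0$ on $[p,q]$, then
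$$
\Big|\sum_{n=p}^qe(\phi(n))\Big|\leq\big(|\phi'(q)-\phi'(p)|+2\big)\big(4\rho^{-1/2}+3\big).
$$
For fixed $\beta\neq0$, this estimate, Lemma~\ref{L:hardy}, and \eqref{E:L} show that the sum of $e(\xi n+\beta a(n))$ over $I_j$ is $O_\beta(|a''(m_j)|^{-1/2})=o(|I_j|)$. Hence
\begin{equation}\label{E:weyl}
\E_{n\in I_j}e(\xi n+\beta a(n))\to0\quad\text{unless }\beta=0\text{ and }\xi\in\Z,
\end{equation}
the case $\beta=0$ being a geometric sum. Part (i) follows from Weyl's criterion.

By (i), the endpoints of $J$ can be moved to a fine finite grid at a small cost, so it suffices to prove (ii) for a fixed $J$. The summand equals $\psi(\{a(n)\})\,e(\xi n-\eta a(n))$, where $\psi(x)={\bf 1}_J(x)e(\eta x)$ is Riemann integrable. By (i) again, we may replace $\psi$ by a trigonometric polynomial with arbitrarily small error. This leaves the averages \eqref{E:weyl} with $\beta=k-\eta$, $k\in\Z$, and they all tend to $0$.
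\end{proof}

\subsection{Step sequences}

\begin{definition}
A sequence $(y_n)$ with values in any set is a \emph{step sequence} if there are $C\in\N$ and functions $y^{(j)}$ on $[0,1)$ with the following properties. Each $y^{(j)}$ is constant on the cells of a partition of $[0,1)$ into at most $C$ intervals, and for all $n$ outside a set of density zero,
$$
y_n=y^{(j)}(\{a(n)\}),\quad\text{where }n\in I_j.
$$
\end{definition}

No relation is required between the functions $y^{(j)}$ for different $j$.

\begin{lemma}\label{L:step}
Any fixed function of finitely many step sequences is a step sequence. If $(y_n)$ is a step sequence and $h\in\N$, then so is $(y_{n+h})$. So is $(v_{n+h}-v_n)$; in fact, outside a set of density zero,
\begin{equation}\label{E:gap}
v_{n+h}-v_n=[\{a(n)\}+h\alpha_j],\quad\text{where }n\in I_j.
\end{equation}
\end{lemma}

\begin{proof}
For the first claim, take common refinements of the partitions. By Lemma~\ref{L:hardy} and \eqref{E:L}, there are $\delta_j\to0$ such that
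$$
|a(n+h)-a(n)-h\alpha_j|\leq\delta_j\quad\text{for }n\in I_j.
$$
Discard the last $h$ elements of each $I_j$, and those $n$ for which $n+h$ is exceptional for $(y_n)$. Discard also those $n\in I_j$ for which $a(n)+h\alpha_j$ lies, modulo $1$, within $\delta_j$ of $0$ or of an endpoint of a cell of $y^{(j)}$. By Lemma~\ref{L:exp}(i), we have discarded a set of density zero. For the remaining $n\in I_j$ we have \eqref{E:gap} and $y_{n+h}=y^{(j)}(\{\{a(n)\}+h\alpha_j\})$.
\end{proof}

\subsection{Good pairs}

\begin{definition}
A pair $(T,S)$ of unitary operators on $H$ is \emph{good} if
\begin{equation}\label{E:good}
\lim_{N\to\infty}\E_{n\leq N}\big(\ip{T^nF}{S^{v_n}Y_n}-\ip{P_SP_TF}{Y_n}\big)=0
\end{equation}
for every $F\in H$ and every bounded step sequence $(Y_n)$ in $H$.
\end{definition}

\begin{lemma}\label{L:comm}
Every commuting pair is good.
\end{lemma}

\begin{proof}
Here $P_SP_T$ is the projection onto the jointly invariant vectors, and for those \eqref{E:good} is trivial. So assume that $P_SP_TF=0$ and $\norm{Y_n}\leq1$. The joint spectral measure $\nu$ of $F$ on $[0,1)^2$ then has no atom at $(0,0)$. After changing $(Y_n)$ on a set of density zero, we can write it on each $I_j$ as a sum of at most $C$ terms ${\bf 1}_J(\{a(n)\})Y$ with $\norm{Y}\leq1$. Thus
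$$
\big|\E_{n\in I_j}\ip{T^nF}{S^{v_n}Y_n}\big|
\leq C\sup_J\norm{\E_{n\in I_j}{\bf 1}_J(\{a(n)\})S^{-v_n}T^nF}
\leq C\norm{\varepsilon_j}_{L^2(\nu)},
$$
where $\varepsilon_j(\xi,\eta)$ is the supremum in Lemma~\ref{L:exp}(ii). The right-hand side tends to $0$ by dominated convergence.
\end{proof}

\begin{lemma}\label{L:strong}
If $(T,S)$ is good, then $\E_{n\leq N}S^{-v_n}T^n\to P_SP_T$ strongly.
\end{lemma}

\begin{proof}
For $n\in I_j$ let $Y_n=\E_{m\in I_j}S^{-v_m}T^mF-P_SP_TF$. This is a bounded step sequence, and \eqref{E:good} says that $\E_{n\leq N}\norm{Y_n}^2\to0$. It remains to note that $\E_{n\leq N}S^{-v_n}T^nF-P_SP_TF=\E_{n\leq N}Y_n+o(1)$.
\end{proof}

\section{Correlation estimates}\label{S:corr}

Throughout this section, $T,S$ are fibered operators on $H=\int^\oplus_\Theta H_\theta\,d\sigma(\theta)$. Given $F\in H$ and $K\in\N$, we define
\begin{equation}\label{E:Fkl}
\Phi=\big(\E_{k\leq K}|T^kF|^2\big)^{1/2},\qquad
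F_{k,l}=\frac{T^kF\otimes\overline{T^lF}}{\Phi}\in\tilde H\quad(1\leq k,l\leq K).
\end{equation}
Both depend on $K$, although the notation does not show it.

\subsection{Passing to the tensor square}

\begin{proposition}\label{P:vdc}
Suppose that $(\tilde T,\tilde S)$ is good. Let $F\in H$, and let $(Y_n)$ be a step sequence in $H$ with $\norm{Y_n}\leq1$. Then for every $K\in\N$,
$$
\limsup_{N\to\infty}\norm{\E_{n\leq N}\fip{T^nF}{S^{v_n}Y_n}}_{L^1(\sigma)}^4
\leq\norm{F}^2\,\E_{k,l\leq K}\norm{P_{\tilde S}P_{\tilde T}F_{k,l}}^2.
$$
\end{proposition}

\begin{proof}
Put
$$
W_{n,k}=S^{v_{n+k}-v_n}Y_{n+k},\qquad
\Psi_n=\big(\E_{k\leq K}|W_{n,k}|^2\big)^{1/2},\qquad
Y_{n,k,l}=\frac{W_{n,k}\otimes\overline{W_{n,l}}}{\Psi_n}.
$$
Then
\begin{equation}\label{E:Ynorm}
\E_{k,l\leq K}\norm{Y_{n,k,l}}^2=\int\Psi_n^2\,d\sigma\leq1.
\end{equation}
By this and Lemma~\ref{L:step}, for fixed $k,l$ the sequence $(Y_{n,k,l})_n$ is a bounded step sequence in $\tilde H$.

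Next define
$$
z_n=\E_{k\leq K}\fip{T^{n+k}F}{S^{v_n}W_{n,k}},\qquad
\omega_n=\hat T^n\Phi\cdot\hat S^{v_n}\Psi_n.
$$
The average in the statement differs from $\E_{n\leq N}z_n$ by $O(K\norm{F}/N)$ in $L^1(\sigma)$. We have
$$
(\hat T^n\Phi)^2=\E_{k\leq K}|T^{n+k}F|^2,\qquad
(\hat S^{v_n}\Psi_n)^2=\E_{k\leq K}|S^{v_n}W_{n,k}|^2.
$$
So the Cauchy--Schwarz inequality gives $|z_n|\leq\omega_n$ and $\int\omega_n\,d\sigma\leq\norm{F}$. Expanding the square and using \eqref{E:equiv}, we find
$$
\frac{|z_n|^2}{\omega_n}=\E_{k,l\leq K}\fip{\tilde T^nF_{k,l}}{\tilde S^{v_n}Y_{n,k,l}}.
$$
We apply the Cauchy--Schwarz inequality with the weight $\omega_n$, and then use that $(\tilde T,\tilde S)$ is good:
\begin{align*}
\Big(\E_{n\leq N}\int|z_n|\,d\sigma\Big)^2
&\leq\norm{F}\ \E_{k,l\leq K}\,\E_{n\leq N}\ip{\tilde T^nF_{k,l}}{\tilde S^{v_n}Y_{n,k,l}}\\
&=\norm{F}\ \E_{n\leq N}\,\E_{k,l\leq K}\ip{P_{\tilde S}P_{\tilde T}F_{k,l}}{Y_{n,k,l}}+o(1).
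\end{align*}
A last application of the Cauchy--Schwarz inequality, together with \eqref{E:Ynorm}, finishes the proof.
\end{proof}

\subsection{Two cases in which the bound tends to zero}
Let $\cE$ be the closed linear span of the vectors $F\in H$ that satisfy $TF=\lambda F$ for some $\tau_T$-invariant multiplier $\lambda$.

\begin{lemma}\label{L:first}
If $F\perp\cE$, then $\E_{k,l\leq K}\norm{P_{\tilde T}F_{k,l}}^2\to0$ as $K\to\infty$.
\end{lemma}

\begin{proof}
Let $\Theta_T$ be as in Lemma~\ref{L:finite}. Replacing $F$ by ${\bf 1}_{\Theta_T}F$ preserves the hypothesis and does not change $P_{\tilde T}F_{k,l}$. So we may restrict to $\Theta_T$ and, after changing the measure, assume that $\tau=\tau_T$ preserves $\sigma$. Let $\cI$ be the $\sigma$-algebra of $\tau$-invariant sets.

Since $\fip{TF'}{TF''}=\fip{F'}{F''}\circ\tau$ for all $F',F''\in H$, the sequence $m\mapsto\E(\fip{T^mF}{F}|\cI)(\theta)$ is positive definite for almost every $\theta$. Write it as $\hat\rho_\theta(m)$, where $(\rho_\theta)$ is an $\cI$-measurable family of measures.

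Fix $M\in\N$. Every $Z\in\tilde H$ satisfies $\norm{P_{\tilde T}Z}\leq\|\E_{m\leq M}\tilde T^mZ\|$. By \eqref{E:equiv}, this gives
$$
\E_{k,l\leq K}\norm{P_{\tilde T}F_{k,l}}^2\leq
\E_{m,m'\leq M}\int\frac{\big|\E_{k\leq K}\fip{T^{m+k}F}{T^{m'+k}F}\big|^2}{(\Phi\circ\tau^m)\,(\Phi\circ\tau^{m'})}\,d\sigma.
$$
Let $K\to\infty$. By the pointwise ergodic theorem, the integrand converges almost everywhere to $|\hat\rho_\theta(m-m')|^2/\hat\rho_\theta(0)$. It is bounded by $(\Phi^2\circ\tau^m+\Phi^2\circ\tau^{m'})/2$. These bounds are uniformly integrable, because $\Phi^2$ is an ergodic average of $|F|^2\in L^1(\sigma)$. Therefore
$$
\limsup_{K\to\infty}\E_{k,l\leq K}\norm{P_{\tilde T}F_{k,l}}^2
\leq\int\E_{m,m'\leq M}\frac{|\hat\rho_\theta(m-m')|^2}{\hat\rho_\theta(0)}\,d\sigma(\theta).
$$
The new integrand is at most $\hat\rho_\theta(0)$, which is integrable. Let $M\to\infty$ and apply Lemma~\ref{L:wiener}. For some $\tau$-invariant multiplier $\lambda$, the left-hand side is at most
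$$
\int\rho_\theta(\{\lambda(\theta)\})\,d\sigma(\theta)
=\lim_{M\to\infty}\E_{m\leq M}\ip{(\bar\lambda T)^mF}{F}
=\norm{P_{\bar\lambda T}F}^2.
$$
This vanishes, since the range of $P_{\bar\lambda T}$ lies in $\cE$.
\end{proof}

\begin{lemma}\label{L:second}
Let $\lambda$ be a multiplier and $Z\in\tilde H$. Suppose that for every $\tau_S$-invariant multiplier $\lambda'$, the vector $Z$ vanishes almost everywhere on $\{\lambda=\lambda'\}$. Then
$$
\lim_{K\to\infty}\E_{k,l\leq K}\big\|P_{\tilde S}(\lambda^{k-l}Z)\big\|^2=0.
$$
\end{lemma}

\begin{proof}
By Lemma~\ref{L:finite} we may assume that $\tau=\tau_S$ preserves $\sigma$. Let $\cI$ be the $\sigma$-algebra of $\tau$-invariant sets, and put $D_w=|\E_{k\leq K}(\bar\lambda\cdot\lambda\circ\tau^w)^k|^2$. Using the mean ergodic theorem twice, we get
\begin{align*}
\E_{k,l\leq K}\big\|P_{\tilde S}(\lambda^{k-l}Z)\big\|^2
&=\lim_{W\to\infty}\E_{w\leq W}\int D_w\cdot\fip{\tilde S^wZ}{Z}\,d\sigma\\
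&\leq\lim_{W\to\infty}\E_{w\leq W}\int D_w\cdot(|Z|\circ\tau^w)\cdot|Z|\,d\sigma\\
&=\int\E_{k,l\leq K}\big|\E(\lambda^{k-l}|Z|\,\big|\,\cI)\big|^2\,d\sigma.
\end{align*}
Let $\rho_\theta$ be the conditional distribution of $\lambda$ given $\cI$, weighted by $|Z|$, so that $\hat\rho_\theta(m)=\E(\lambda^m|Z|\,|\,\cI)(\theta)$. For every $\cI$-measurable multiplier $\lambda'$,
$$
\int\rho_\theta(\{\lambda'(\theta)\})\,d\sigma(\theta)=\int_{\{\lambda=\lambda'\}}|Z|\,d\sigma=0.
$$
By Lemma~\ref{L:wiener}, $\E_{k,l\leq K}|\hat\rho_\theta(k-l)|^2\to0$ almost everywhere. These functions are bounded by $\E(|Z|\,|\,\cI)^2\in L^1(\sigma)$, so dominated convergence applies.
\end{proof}

\section{Induction on the derived length and proof of convergence}\label{S:proof}

\subsection{The inductive step}

\begin{proposition}\label{P:ext}
Let $T,S$ be fibered operators on $H$, and suppose that $(\tilde T,\tilde S)$ is good. Then $(T,S)$ is good. Moreover, for all $F,Y\in H$,
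\begin{equation}\label{E:L1}
\lim_{N\to\infty}\E_{n\leq N}\fip{T^nF}{S^{v_n}Y}=\fip{P_TF}{P_SY}\quad\text{in }L^1(\sigma).
\end{equation}
\end{proposition}

\begin{proof}
Call $F$ \emph{regular for $(T,S)$} if \eqref{E:good} holds for all bounded step sequences $(Y_n)$ and \eqref{E:L1} holds for all $Y$. The regular vectors form a closed subspace. By the mean ergodic theorem, regularity of $F$ depends on $T$ only through the sequence $(T^nF)_{n\in\N}$. We have to show that every vector is regular.

\medskip\noindent\textbf{Step 1: $T$ is a $\tau_S$-invariant multiplier $\lambda$.}
Then $\lambda$ commutes with $S$, and \eqref{E:good} follows from Lemma~\ref{L:comm}. Lemmas~\ref{L:comm} and \ref{L:strong}, applied to the pair $(\bar\lambda,S^{-1})$, give
$$
\E_{n\leq N}\fip{\lambda^nF}{S^{v_n}Y}
=\fip{F}{\E_{n\leq N}\bar\lambda^nS^{v_n}Y}\longrightarrow\fip{F}{P_\lambda P_SY}
$$
in $L^1(\sigma)$. Since $P_\lambda$ is multiplication by ${\bf 1}_{\{\lambda=1\}}$, this is \eqref{E:L1}.

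\medskip\noindent\textbf{Step 2: $T$ is an arbitrary multiplier $\lambda$.}
Choose $\tau_S$-invariant multipliers $\lambda_1=1,\lambda_2,\lambda_3,\ldots$ for which $\bigcup_i\{\lambda=\lambda_i\}$ has the largest possible measure. Partition this union into sets $E_i\subset\{\lambda=\lambda_i\}$, $i\geq1$, and let $E_0$ be its complement. It suffices to treat vectors $F$ supported on a single $E_i$.

If $i\geq1$, then $\lambda^nF=\lambda_i^nF$ for all $n$, and $F$ is regular by Step 1.

Suppose that $F$ is supported on $E_0$. Then $P_\lambda F=0$. By \eqref{E:kill} and Lemma~\ref{L:comm}, the pair $(\tilde\lambda,\tilde S)$ is good, so Proposition~\ref{P:vdc} applies to $(\lambda,S)$. In \eqref{E:Fkl} we now have $\Phi=|F|$ and
$$
F_{k,l}=\lambda^{k-l}Z,\qquad\text{where }Z=F\otimes\overline F/|F|.
$$
By maximality, $\lambda$ differs almost everywhere on $E_0$ from any given $\tau_S$-invariant multiplier. So Lemma~\ref{L:second} shows that the bound in Proposition~\ref{P:vdc} tends to $0$ as $K\to\infty$. Hence the averages of $\fip{\lambda^nF}{S^{v_n}Y_n}$ tend to $0$ in $L^1(\sigma)$ for every bounded step sequence, and $F$ is regular.

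\medskip\noindent\textbf{Step 3: the general case.}
Suppose that $TF=\lambda F$ with $\lambda$ a $\tau_T$-invariant multiplier. Then $T^nF=\lambda^nF$ for all $n$, and $F$ is regular by Step 2. Thus every vector in $\cE$ is regular.

If $F\perp\cE$, then $P_TF=0$. Since $(\tilde T,\tilde S)$ is good, Proposition~\ref{P:vdc} and Lemma~\ref{L:first} show that the averages of $\fip{T^nF}{S^{v_n}Y_n}$ tend to $0$ in $L^1(\sigma)$ for every bounded step sequence. So $F$ is regular in this case too.
\end{proof}

\subsection{Proof of the limit formula}

\begin{proposition}\label{P:solv}
Every pair of unitary operators that generates a virtually solvable group is good.
\end{proposition}

\begin{proof}
The group $G$ generated by $T,S$ has a solvable normal subgroup $G_0$ of finite index. We induct on the derived length of $G_0$.

If $G_0$ is trivial, then $T$ has finite order and $H$ is spanned by eigenvectors of $T$. For an eigenvector with eigenvalue $z$, property \eqref{E:good} follows from Lemma~\ref{L:comm} for the pair $(z\cdot\mathrm{Id},S)$.

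Otherwise, let $M$ be the last non-trivial term of the derived series of $G_0$. It is abelian and normal in $G$. Decompose $H$ as in Theorem~\ref{T:mackey}. By \eqref{E:kill}, the homomorphism $V\mapsto\tilde V$ is trivial on $M$. So the image of $G_0$ has smaller derived length, and it is a normal subgroup of finite index in the group generated by $\tilde T,\tilde S$. By the induction hypothesis $(\tilde T,\tilde S)$ is good. By Proposition~\ref{P:ext}, so is $(T,S)$.
\end{proof}

Theorem~\ref{T:operators} follows from Proposition~\ref{P:solv} and Lemma~\ref{L:strong}.

\begin{proof}[Proof of \eqref{E:main}]
View $H=L^2(\mu)$ as a direct integral over $(X,\mu)$ with all fibers equal to $\C$. The operators $T,S$ are fibered, $\tilde H=H$, and $(\tilde T,\tilde S)=(T,S)$. This pair is good by Proposition~\ref{P:solv}. So \eqref{E:L1} holds with $F=f$ and $Y=\bar g$, which is \eqref{E:main} with convergence in $L^1(\mu)$. The averages are uniformly bounded, so they also converge in $L^2(\mu)$.
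\end{proof}

The second assertion of Theorem~\ref{T:main} is proved in Section~\ref{SS:necessary}.

\subsection{Proof of Theorem~\ref{T:several}}
As in \cite{Fr15}, we handle the sublinear iterates by averaging over short intervals. Take $a(t)=t^c$ and $x_n=T^nf\cdot S^{v_n}g$. We claim that
\begin{equation}\label{E:local}
\lim_{K\to\infty}\limsup_{N\to\infty}\E_{n\leq N}\norm{\E_{k\leq K}x_{n+k}-P_Tf\cdot P_Sg}_{L^2(\mu)}^2=0.
\end{equation}
For $S$-invariant $g$ this is the mean ergodic theorem. So assume that $P_Sg=0$. After expanding the square, it suffices to show that $\E_{n\leq N}\ip{x_{n+h}}{x_n}\to0$ for each $h\in\N$.

Let $w_n=v_{n+h}-v_n$. We have $\ip{x_{n+h}}{x_n}=\ip{T^nF}{S^{v_n}Y_n}$, where $F=T^hf\cdot\bar f$ and $Y_n=S^{w_n}\bar g\cdot g$ is a bounded step sequence. By Proposition~\ref{P:solv},
$$
\E_{n\leq N}\ip{x_{n+h}}{x_n}=\int P_SP_TF\cdot\bar g\cdot\E_{n\leq N}S^{w_n}g\ d\mu+o(1).
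$$
By the spectral theorem, it remains to check that $\E_{n\leq N}e(\eta w_n)\to0$ for $\eta\notin\Z$. Put $\psi(y)=\int_0^1e(\eta[x+y])\,dx$. The function $\psi(y)e(-\eta y)$ is continuous and $1$-periodic. By \eqref{E:gap}, Lemma~\ref{L:exp}(i), and \eqref{E:L},
$$
\E_{n\leq N}e(\eta w_n)=\E_{n\leq N}\psi(ha'(n))+o(1).
$$
Uniform approximation by trigonometric polynomials reduces the right-hand side to averages of $e((\eta+k)hc\,n^{c-1})$ with $k\in\Z$. These tend to $0$ by Fej\'er's theorem \cite{KN74}, since $0<c-1<1$. This proves \eqref{E:local}.

Now let $Z_n=\prod_iR_i^{[n^{c_i}]}h_i$. These functions are uniformly bounded, and $Z_{n+1}=Z_n$ for all $n$ outside a set of density zero. Hence, for fixed $K$,
$$
\E_{n\leq N}Z_nx_n=\E_{n\leq N}\big(Z_n\cdot\E_{k\leq K}x_{n+k}\big)+o(1).
$$
By \eqref{E:local}, it follows that $\E_{n\leq N}Z_nx_n-P_Tf\cdot P_Sg\cdot\E_{n\leq N}Z_n\to0$ in $L^2(\mu)$. Finally, for distinct exponents in $(0,1)$ and arbitrary transformations, $\E_{n\leq N}Z_n\to\prod_iP_{R_i}h_i$ in $L^2(\mu)$ by \cite[Theorem 2.7]{Fr10}. \qed

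\section{Necessity of the hypotheses}

\subsection{The growth condition}\label{SS:necessary}
Suppose that $a$ is subquadratic and not admissible. Then $b(t)=a(t)-\alpha t$ is $O(\log t)$ for some $\alpha\in\R$, and by l'H\^opital's rule $tb'(t)$ is bounded for large $t$. So there is $C$ such that $|b(n)-b(N)|\leq C$ whenever $N$ is large and $N/10\leq n\leq N$.

On $\R/\Z$ take $Tx=x-\eta\alpha$, $Sx=x+\eta$, and $f(x)=g(x)=e(x)$, where $0<\eta<1$. Then $P_Sg=0$, while the average in \eqref{E:main} has modulus
$$
\big|\E_{n\leq N}\,e\big(\eta(b(n)-\{a(n)\})\big)\big|.
$$
If $\eta$ is small in terms of $C$, this is at least $1/2$ for all large $N$. The proof of Theorem~\ref{T:main} is now complete.

\subsection{Proof of Theorem~\ref{T:counter}}
As in \cite{FLW12}, we permute and flip the coordinates of a Bernoulli system. We choose the permutation so that the resulting group is amenable.

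\medskip
(i) Let $v_n=[a(n)]$. By assumption $v_{n+1}-v_n\to\infty$. Choose $n_0\in\N$ such that $v_{n_0}\geq n_0$ and $(v_n)_{n\geq n_0}$ is strictly increasing. Put
$$
u_n=n\ \ (0\leq n<n_0),\qquad u_n=v_n\ \ (n\geq n_0),\qquad u_{-n}=-u_n.
$$
Let $\pi$ be the permutation of $\Z$ that sends $u_n$ to $u_{n+1}$ for every $n\in\Z$ and fixes all other integers. Given signs $(\epsilon_m)_{m\in\Z}$, define transformations of $X=\{-1,1\}^\Z$, with the uniform product measure, by
$$
(Sx)_m=x_{m+1},\qquad(Tx)_m=\epsilon_m\,x_{\pi(m)}.
$$
For $f(x)=x_0$ and $n\geq n_0$ we get
$$
T^nf\cdot S^{v_n}f=\epsilon_{u_0}\epsilon_{u_1}\cdots\epsilon_{u_{n-1}}.
$$
The right-hand side can be any sequence of signs, in particular one whose averages diverge. If instead it equals $-1$ for all $n$, then $A=\{x\colon x_0=1\}$ satisfies $T^{-n}A\cap S^{-v_n}A=\emptyset$ for $n\geq n_0$.

It remains to check amenability. The transformations $T,S$ lie in an extension of $\Gamma$ by the abelian group of sign changes, where $\Gamma$ is the permutation group generated by $\pi$ and the shift of $\Z$. The conjugates of $\pi$ by powers of the shift are supported on the translates of $\{u_n\colon n\in\Z\}$. Since the gaps of this set tend to infinity in both directions, any two distinct translates have finite intersection. So the conjugates commute modulo the normal subgroup of $\Gamma$ formed by its finitely supported permutations. This subgroup is locally finite, and the quotient of $\Gamma$ by it is metabelian. Hence $T,S$ generate an elementary amenable group.

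\medskip
(ii) If $G$ is virtually solvable, then so are its subgroups and their quotients, and Theorem~\ref{T:main} and Corollary~\ref{C:rec} apply. Otherwise, by the Tits alternative \cite{Ti72}, $G$ contains a free group on two generators $t,s$. Let $t,s$ act as the transformations $T,S$ of part (i), and co-induce this action to $G$. Restricted to the free subgroup, the co-induced action has the original one as a factor. So both counterexamples of part (i) lift to actions of $G$. \qed

\begin{thebibliography}{99}

\bibitem{Be87} V.~Bergelson. Weakly mixing PET. \emph{Ergodic Theory Dynam. Systems} \textbf{7} (1987), 337--349.

\bibitem{BL02} V.~Bergelson, A.~Leibman. A nilpotent Roth theorem. \emph{Invent. Math.} \textbf{147} (2002), 429--470.

\bibitem{BL04} V.~Bergelson, A.~Leibman. Failure of the Roth theorem for solvable groups of exponential growth. \emph{Ergodic Theory Dynam. Systems} \textbf{24} (2004), 45--53.

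\bibitem{Bos94} M.~Boshernitzan. Uniform distribution and Hardy fields. \emph{J. Analyse Math.} \textbf{62} (1994), 225--240.

\bibitem{Chu11} Q.~Chu. Multiple recurrence for two commuting transformations. \emph{Ergodic Theory Dynam. Systems} \textbf{31} (2011), 771--792.

\bibitem{CL84} J.-P.~Conze, E.~Lesigne. Th\'eor\`emes ergodiques pour des mesures diagonales. \emph{Bull. Soc. Math. France} \textbf{112} (1984), 143--175.

\bibitem{DKKST} S.~Donoso, A.~Koutsogiannis, B.~Kuca, W.~Sun, K.~Tsinas. Seminorm estimates and joint ergodicity for pairwise independent Hardy sequences. \texttt{arXiv:2410.15130}.

\bibitem{Fr10} N.~Frantzikinakis. Multiple recurrence and convergence for Hardy sequences of polynomial growth. \emph{J. Analyse Math.} \textbf{112} (2010), 79--135.

\bibitem{Fr15} N.~Frantzikinakis. A multidimensional Szemer\'edi theorem for Hardy sequences of different growth. \emph{Trans. Amer. Math. Soc.} \textbf{367} (2015), 5653--5692.

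\bibitem{Fr22} N.~Frantzikinakis. Furstenberg systems of Hardy field sequences and applications. \emph{J. Analyse Math.} \textbf{147} (2022), 333--372.

\bibitem{FLW12} N.~Frantzikinakis, E.~Lesigne, M.~Wierdl. Random sequences and pointwise convergence of multiple ergodic averages. \emph{Indiana Univ. Math. J.} \textbf{61} (2012), 585--617.

\bibitem{Fu77} H.~Furstenberg. Ergodic behavior of diagonal measures and a theorem of Szemer\'edi on arithmetic progressions. \emph{J. Analyse Math.} \textbf{31} (1977), 204--256.

\bibitem{FK78} H.~Furstenberg, Y.~Katznelson. An ergodic Szemer\'edi theorem for commuting transformations. \emph{J. Analyse Math.} \textbf{34} (1978), 275--291.

\bibitem{KKS26} A.~Koutsogiannis, B.~Kuca, W.~Sun. Structure of 2-step nilpotent ergodic averages for distinct-degree polynomials. \texttt{arXiv:2607.29368}.

\bibitem{KN74} L.~Kuipers, H.~Niederreiter. \emph{Uniform distribution of sequences.} Wiley-Interscience, New York, 1974.

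\bibitem{Le98} A.~Leibman. Multiple recurrence theorem for measure preserving actions of a nilpotent group. \emph{Geom. Funct. Anal.} \textbf{8} (1998), 853--931.

\bibitem{Ma58} G.~Mackey. Unitary representations of group extensions. I. \emph{Acta Math.} \textbf{99} (1958), 265--311.

\bibitem{Ta79} M.~Takesaki. \emph{Theory of operator algebras I.} Springer, New York, 1979.

\bibitem{Ti72} J.~Tits. Free subgroups in linear groups. \emph{J. Algebra} \textbf{20} (1972), 250--270.

\bibitem{Wa12} M.~Walsh. Norm convergence of nilpotent ergodic averages. \emph{Ann. of Math.} \textbf{175} (2012), 1667--1688.

\bibitem{Zi76} R.~Zimmer. Extensions of ergodic group actions. \emph{Illinois J. Math.} \textbf{20} (1976), 373--409.

\end{thebibliography}
\end{document}
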